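\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ps}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fe}{\mathfrak e}
\newcommand{\hQ}{\widehat Q}

\title[Crystallization of Lieb--Thirring optimizers]{Crystallization of Lieb--Thirring optimizers in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the optimizers of the rank $N$ Lieb--Thirring inequality in dimension four, for every $N$, as the Riesz exponent $\gamma$ tends to zero. They consist of identical wells, centered at the points of a sphere packing with the largest possible number of contacts per sphere. For large $N$ these packings coincide, around most of their points, with the lattice $D_4$. This proves the crystallization scenario of Frank, Gontier and Lewin in the iterated limit $\gamma\to0$, $N\to\infty$. We also find the leading order of the binding energy, which is exponentially small and proportional to the mean number of contacts.
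\end{abstract}

\maketitle

\section{Introduction}

For $0\le V\in L^{\gamma+d/2}(\R^d)$, let $\nu_1(V)\ge\nu_2(V)\ge\cdots$ be the absolute values of the negative eigenvalues of $-\Delta-V$, completed by zeros. The finite-rank Lieb--Thirring inequality is
\begin{equation}\label{LT}
\sum_{j=1}^N\nu_j(V)^\gamma\le L^{(N)}_{\gamma,d}\int_{\R^d}V^{\gamma+d/2}.
\end{equation}
Its best constant increases with $N$ to the Lieb--Thirring constant $L_{\gamma,d}$. Lieb and Thirring \cite{LT} expected $L_{\gamma,d}$ to be either $L^{(1)}_{\gamma,d}$ or the semiclassical constant. This is known for $\gamma\ge3/2$ \cite{LW} and has recently been proved on the line \cite{RS,OAI}, in the plane for small $\gamma$ \cite{FI}, and for $\gamma\geq1$ in large dimensions \cite{CDL}.

A third behavior occurs in other ranges. Frank, Gontier and Lewin \cite{FGL2,FGL} proved that \eqref{LT} has optimizers, and that $L^{(2N)}_{\gamma,d}>L^{(N)}_{\gamma,d}$ for all $N$ when $\gamma>\max(0,2-d/2)$. Optimal potentials then attract each other. They proposed in \cite{FGL3} that the optimizers become periodic as $N\to\infty$, on the basis of an integrable case on the line and of simulations in the plane. To our knowledge, no optimizer with $N\ge2$ has been identified in this range when $d\ge2$.

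We treat the dimension $d=4$, where binding starts at $\gamma=0$. For fixed $N$ and $\gamma\to0$ we prove the following.
\begin{itemize}
\item \textsl{(Shape)} Every optimizer is asymptotically a sum of \textbf{identical wells}, placed on a \textbf{sphere packing with maximal mean contact number}.
\item \textsl{(Binding energy)} The difference $L^{(N)}_{\gamma,4}-L^{(1)}_{\gamma,4}$ is asymptotically this contact number times $L^{(2)}_{\gamma,4}-L^{(1)}_{\gamma,4}$.
\item \textsl{(Crystallization)} As $N\to\infty$, the packings converge locally to the \textbf{lattice $D_4$}.
\end{itemize}
No symmetry or ansatz is imposed on $V$. The order of the two limits is a real restriction: our estimates are not uniform in $N$, and we do not determine $L_{\gamma,4}$ at a fixed $\gamma>0$.

The closest earlier work is \cite{FGL}, where the attraction of two distant wells is computed, and \cite{FI}, where a decomposition into wells and an interaction matrix are used to exclude binding in the plane. Our problem reduces to one of sticky spheres, as studied for classical particles in \cite{HR,Th}. The treatment of several bubbles uses ideas from \cite{Ba,BE}.

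The results are stated in Section~\ref{s:results} and proved in the remaining sections.

\section{Main results}\label{s:results}

From now on $d=4$ and $p=2+\gamma$. We call $W=W_\gamma$ the radial optimizer for $L^{(1)}_{\gamma,4}$ with $\nu_1(W)=1$. Its $L^p$ norm has a positive limit as $\gamma\to0$.

\subsection{Crystallization}
A \emph{packing} is a finite set $Y\subset\R^4$ whose points are at mutual distances $\ge1$. A \emph{contact} is a pair at distance $1$. Let $z(Y)$ be twice the number of contacts divided by $\#Y$, and put
$$z_N:=\max_{\#Y\le N}z(Y),\qquad R_\gamma:=\frac5{2\gamma}\log\frac1\gamma .$$
For instance $z_N=N-1$ for $N\le5$, with the regular simplex as the only maximizer.

\begin{theorem}[Optimizers for small $\gamma$]\label{t:main}
Let $N\ge2$. As $\gamma\to0$,
\begin{equation}\label{main}
\boxed{\frac{L^{(N)}_{\gamma,4}-L^{(1)}_{\gamma,4}}{L^{(2)}_{\gamma,4}-L^{(1)}_{\gamma,4}}\longrightarrow z_N,\qquad
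L^{(2)}_{\gamma,4}-L^{(1)}_{\gamma,4}=e^{-(2+o(1))R_\gamma}.}
\end{equation}
Let $V_\gamma$ be any optimizers for $L^{(N)}_{\gamma,4}$ along a sequence $\gamma\to0$. After translations, rescalings $t^2V_\gamma(t\,\cdot)$ and extraction of a subsequence, there are a packing $Y=\{y_1,\dots,y_m\}$ with $m\le N$ and $z(Y)=z_N$, and points $y_i^\gamma\to y_i$, such that
\begin{equation}\label{shape}
\boxed{\Big\|V_\gamma-\sum_{i=1}^mW_\gamma(\cdot-R_\gamma y_i^\gamma)\Big\|_{L^p(\R^4)}\longrightarrow0.}
\end{equation}
\end{theorem}

We normalize $D_4$ to have minimal distance one.

\begin{corollary}[The lattice $D_4$]\label{c:D4}
We have $z_N\to24$. Let $Y_N$ be any packing given by Theorem~\ref{t:main} and let $\rho>0$. The proportion of points $y\in Y_N$ such that $Y_N$ coincides in $B_\rho(y)$ with an isometric copy of $D_4$ tends to one as $N\to\infty$.
\end{corollary}

The length $R_\gamma$ comes from a balance. Two wells at distance $R$ gain an amount proportional to $R^{-9/2}e^{-(2-\gamma)R}$ from the nonlinearity, and lose one proportional to $R^{-2}e^{-2R}$ from orthogonality. The difference has a peak of width one near $R_\gamma$. Its height is only a fraction $\gamma$ of either term, so both are needed with relative accuracy $o(\gamma)$.

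\subsection{The critical case}
We need to know the optimizing sequences at $\gamma=0$. Let $\mu_j(V)$ be the eigenvalues of $\sqrt V(-\Delta)^{-1}\sqrt V$ in decreasing order, and put
$$U(x)=\frac{\sqrt8}{1+|x|^2},\qquad L_0=\Big(\int U^4\Big)^{-1}=\frac3{32\pi^2}.$$
A \emph{bubble} is a potential $\delta^{-2}U((x-x_0)/\delta)^2$.

\begin{theorem}[Critical case]\label{t:CLR}
If $0\le V\in L^2(\R^4)$ and $\mu_n(V)\ge1$, then $L_0\int V^2\ge n$. Equality requires that $n=1$ and that $V$ is a bubble.
\end{theorem}

The inequality was conjectured in \cite{GGM} and proved there for radial $V$. The case $n=2$ is in \cite{AH}. The bubble decomposition \cite[Thm.~7]{FGL} writes any optimizing sequence as a sum of asymptotically orthogonal optimizers of lower rank. By Theorem~\ref{t:CLR} these all have rank one, so that
\begin{equation}\label{bubbles}
\mu_n(V)\ge1,\quad L_0\!\int V^2\to n\quad\Longrightarrow\quad V=\sum_{i=1}^n\delta_i^{-2}U\Big(\frac{\cdot-x_i}{\delta_i}\Big)^2+o(1)_{L^2}
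\end{equation}
along a subsequence, with $\delta_i\delta_j/(\delta_i^2+\delta_j^2+|x_i-x_j|^2)\to0$ for $i\ne j$.

\section{Proof of Theorem~\ref{t:CLR} (critical case)}

We pass to $\mathbb S^4\subset\R^5$, where $-\Delta$ becomes the operator with Green function $G(x,y)=c_0/(1-x\cdot y)$, $c_0=(8\pi^2)^{-1}$. By density we may assume that $V$ is bounded on the sphere and positive almost everywhere. Optimizers have these properties by \cite[Thm.~9]{FGL}. Let $v=\sqrt V$ and $K=vGv$.

\subsubsection*{Step 1. Flattening the spectrum}
This step is inspired by the theorem of Adamyan, Arov and Krein and its fixed point proof \cite{TV}. Put $\cS Z=\sum_{k=1}^5x_kZx_k$. This map is positive, $\cS1=1$, and $K-\cS K=c_0|v\rangle\langle v|\ge0$. Consider the operators $Z$ with
$$0\le Z\le K,\qquad \cS Z\le Z,\qquad\text{$n$th eigenvalue of $Z$ at least }1 .$$
They form a nonempty norm-compact set. Choose one that minimizes $\Tr(DZ)$, for a fixed injective trace class operator $D\ge0$. We claim that $Z\le1$.

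Let $\Pi$ be the projection onto $\ker(Z-1)$. Suppose that $Y_k\ge0$ satisfies $Y_k\le Z$ and $Y_k\le1$. The operators $A=1-\cS Y_k$ and $A'=Z-\cS Y_k$ are nonnegative and $A\Pi=A'\Pi$. Hence $C=A\Pi(\Pi A\Pi)^{-1}\Pi A$, defined with the pseudo-inverse, satisfies $0\le C\le A$, $C\le A'$ and $C\Pi=A\Pi$. Thus $Y_{k+1}=\cS Y_k+C$ obeys the same bounds as $Y_k$, and $Y_{k+1}\Pi=\Pi$.

Start from $Y_0=0$ and let $Y$ be a limit of the Ces\`aro means. Then $0\le\cS Y\le Y\le Z$, $Y\le1$ and $Y\Pi=\Pi$. For small $s>0$ the operator $(1-s)Z+sY$ belongs to our set. By minimality $Z=Y\le1$. In particular $\dim\ker(Z-1)\ge n$.

Write $Z-\cS Z=c_0\sum_a|g_a\rangle\langle g_a|$. Since $0\le\cS^kZ\le\cS^kK\to0$ weakly, summing the geometric series gives $Z=\sum_ag_aGg_a$. Apply the positive map $e^{t(\cS-1)}$ to $Z\le K$. It multiplies kernels by $e^{-t(1-x\cdot y)}$. After normalization, $Ge^{-t(1-x\cdot y)}$ is a positive definite approximate identity as $t\to\infty$, so Fatou's lemma gives $\sum_ag_a^2\le V$. Thus $Z$ has the kernel $K(x,y)b(x,y)$, where $b=\sum_a(g_a/v)\otimes(g_a/v)$ and $b(x,x)\le1$.

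\subsubsection*{Step 2. A positive matrix function}
The operator $Z_2=\sum_a(g_a/v)Z(g_a/v)\le1$ has the nonnegative kernel $Kb^2$. For $\eta>0$ let $\varphi=(1+\eta-Z_2)^{-1}v\ge v/(1+\eta)$. Let $\psi=(\psi_1,\dots,\psi_n)$ be orthonormal in $\ker(Z-1)$. Iterating $|\psi|\le K|\psi|$ gives $|\psi|\le Cv$. For $g=e\cdot\psi$ with $e\in\R^n$, the Cauchy--Schwarz inequality gives
$$g^2=(Zg)^2\le(Z_2\varphi)\,K(g^2/\varphi)\le(1+\eta)\,\varphi\,K(g^2/\varphi).$$
Put $X=v\psi\psi^T/\varphi$ and $\Phi=GX$. We have shown that $X\le(1+\eta)V\Phi$. As $X$ has rank at most one, $\Tr(\Phi^{-1}X)\le(1+\eta)V$.

After a constant congruence, $\int X=1$. Then $\Phi\ge c_0/2$, and iterating $\Tr\Phi\le(1+\eta)G(V\Tr\Phi)$ bounds $\Phi$ in every $W^{2,s}$, uniformly for $\eta\le1$. Let $\eta\to0$ and return to $\R^4$. We get a positive definite $n\times n$ matrix function $\Phi$, of order $|x|^{-2}$ at infinity, such that
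\begin{equation}\label{Phi}
-\Delta\Phi\ge0,\qquad \Tr\cU\le V,\qquad\text{where }\cU:=-\Phi^{-1}\Delta\Phi .
\end{equation}

\subsubsection*{Step 3. A matrix Gauss--Bonnet formula}
We sum over repeated indices. Let $B_k=\Phi^{-1}\partial_k\Phi$ and
$$S_{jk}=\tfrac12(\partial_jB_k+\partial_kB_j),\quad C_{jk}=\tfrac12(B_jB_k+B_kB_j),\quad s=S_{kk},\quad c=C_{kk}.$$
Then $\cU=-s-c$ and $\partial_jB_k=S_{jk}-\frac12[B_j,B_k]$. Let $P_{jk}$ be the part of $C_{jk}-S_{jk}=(\partial_j\partial_k\Phi^{-1})\Phi$ that is traceless in $j,k$. For the scalar product defined by $\Phi$, the $B_k$ and $P_{jk}$ are symmetric. Hence $\Tr P_{jk}P_{jk}\ge0$ and $\Omega:=-\Tr[B_j,B_k][B_j,B_k]\ge0$. We have
$$\Tr\big(\tfrac34\cU^2-P_{jk}P_{jk}\big)=\Tr(s^2-S_{jk}S_{jk})+\Tr(sc+2S_{jk}C_{jk})+\Tr(c^2-C_{jk}C_{jk}).$$
The three traces on the right equal, respectively,
$$\partial_j\Tr(B_js-B_k\partial_kB_j)+\Omega/4,\qquad\partial_j\Tr(B_jc),\qquad\Omega/4 .$$
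If $\Phi$ is smooth on the sphere, then $B_k\sim-2x_k/|x|^2$ at infinity and the total flux is $8\pi^2n$. Therefore
\begin{equation}\label{GB}
\frac34\int\Tr\cU^2=8\pi^2n+\int\Tr P_{jk}P_{jk}+\frac12\int\Omega .
\end{equation}
These integrals are conformally invariant, so \eqref{GB} extends to our $\Phi$ by approximation on the sphere. The eigenvalues of $\cU$ are nonnegative, so $\Tr\cU^2\le V^2$ by \eqref{Phi}. This proves the inequality.

\subsubsection*{Step 4. Equality}
In case of equality $\cU$ has rank at most one, the $B_k$ commute, and $\partial_j\partial_k\Phi^{-1}=\delta_{jk}A$ with $A$ constant. With $\Lambda=A\Phi$ this reads $\partial_jB_k=B_jB_k-\delta_{jk}\Lambda$, and $\partial_k\Lambda=\Lambda B_k$. Differentiating $[B_j,B_k]=0$ gives $[\Lambda,B_k]=0$. Hence $\cU=4\Lambda-2c$ satisfies $\partial_k\cU=2B_k\cU$, and its kernel does not depend on $x$. For $e$ in this kernel, $\Phi e$ is harmonic and decays, so $e=0$. Thus $n=1$, $1/\Phi$ is a quadratic polynomial, and $V=\cU$ is a bubble.\qed

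\section{Decomposition of optimizers into wells}

In the rest of the paper $N$ is fixed, $\gamma\to0$ along a sequence, and we extract subsequences freely. Constants may depend on $N$. We write
$$L=L^{(N)}_{\gamma,4},\qquad L_1=L^{(1)}_{\gamma,4},\qquad\ell=\log(1/\gamma),\qquad M=\log\ell .$$
Let $V$ be an optimizer and $H=-\Delta-V$. Let $\nu_1\ge\dots\ge\nu_n>0$, with $n\le N$, be the nonzero terms in \eqref{LT}.

\subsubsection*{Step 1. The critical norm}
Test the potential $(1+\gamma)U^2$ with the function $(U-U(C\gamma^{-1/2}))_+$, for a large constant $C$. This gives an eigenvalue of size $\gtrsim\gamma/\ell$, and hence
$$L_0/L\le L_0/L_1\le1+\gamma\ell+C\gamma M .$$
Next apply \eqref{LT} to $V1_{V>\lambda}\ge V-\lambda$ and subtract the result from the equality for $V$. We obtain
$$m(\lambda):=L\int_{V\le\lambda}V^p\le F(\lambda):=\sum_{j=1}^n\big(\nu_j^\gamma-(\nu_j-\lambda)_+^\gamma\big).$$
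Integrating against $\gamma\lambda^{-\gamma-1}d\lambda$ yields
\begin{equation}\label{excess}
\fe:=L_0\!\int V^2-n=\frac{L_0}L\Big(\frac{n\pi\gamma}{\sin\pi\gamma}-J\Big)-n,\qquad J:=\gamma\int_0^\infty\frac{F-m}{\lambda^{\gamma+1}}\,d\lambda\ge0 .
\end{equation}
By Theorem~\ref{t:CLR}, $\fe\ge0$. Hence $\fe+J\lesssim\gamma\ell$ and $L/L_1=1+O(\gamma\ell)$. In particular \eqref{bubbles} applies to $V$, and also to $W$ with $n=1$.

\subsubsection*{Step 2. One well}
The function $Q=W^{(1+\gamma)/2}$ is radial decreasing and satisfies, by \cite[Thm.~3]{FGL},
$$-\Delta Q+Q=WQ,\qquad L_1\int W^p=1,\qquad pL_1\int Q^2=\gamma .$$
Let $g(s)\asymp s^{-2}(1+s)^{1/2}e^{-s}$ be the Green function of $-\Delta+1$. The size of the core in the next lemma goes back to \cite{GS}.

\begin{lemma}\label{l:one}
There is $\delta$ with $\delta^2\ell\asymp\gamma$ such that $\delta^2W(\delta\,\cdot)\to U^2$ in $L^2$ and locally uniformly. Moreover
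$$Q(s)\asymp\delta(\delta+s)^{-2}(1+s)^{1/2}e^{-s},\qquad|Q'(s)/Q(s)+1|\lesssim1/s,$$
and $Q(s)=a\,g(s)(1+O(e^{-s}))$ for $s\ge1$, where $a=\int WQe^{x_1}\asymp\delta$.
\end{lemma}

\begin{proof}
The $L^2$ convergence is \eqref{bubbles}. Elliptic regularity then gives $\delta^{1+\gamma}Q(\delta\,\cdot)\to U$ in $C^1_{\rm loc}$, and $\delta\to0$. As $W$ is decreasing, $W\le3/(4s^2)$ for $s\ge C\delta$. There $s^{-3/2}e^{-s}$ is a supersolution, so
$$WQ\lesssim\delta^{-3-\gamma}(1+s/\delta)^{-4.4}e^{-2.9s}.$$
Let $I$ be the spherical mean of $e^{x_1}$. Newton's formula reads
$$Q(s)=g(s)\int_{|y|<s}WQI+I(s)\int_{|y|>s}WQg .$$
It gives the stated bounds with an extra factor $\delta^{-\gamma}$. Hence $\gamma\asymp\int Q^2\asymp\delta^{2-2\gamma}\log(1/\delta)$, so that $\delta^\gamma\to1$ and $\delta^2\ell\asymp\gamma$.
\end{proof}

A \emph{well} with center $x_i$ and depth $\lambda_i=\kappa_i^2$ is $W_i=\lambda_iW(\kappa_i(\cdot-x_i))$. We attach to it
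$$w_i=\lambda_i^\gamma,\qquad\delta_i=\frac\delta{\kappa_i},\qquad Q_i=W_i^{\frac{1+\gamma}2},\qquad\hQ_i=\delta_i^\gamma Q_i,\qquad u_i=\frac{Q_i}{\|Q_i\|_2}.$$
Lemma~\ref{l:one} gives $Q_i\asymp w_i^{1/2}\hQ_i$, $u_i\asymp(\lambda_i/\gamma)^{1/2}\hQ_i$, and
\begin{equation}\label{norms}
\gamma\lambda_i^{\gamma-1}u_i^2=pL_1Q_i^2,\qquad\lambda_i\|u_i\|_{4/3}^2\lesssim1/\ell,\qquad\|\hQ_i^2-W_i\|_2\lesssim\gamma .
\end{equation}

\subsubsection*{Step 3. Two wells}
For $\kappa_i\ge\kappa_j$ and $r=|x_i-x_j|$ we put
$$R_{ij}=\kappa_jr,\qquad\eps_{ij}=\frac{\delta_i\delta_j}{\delta_j^2+r^2},\qquad\tau_{ij}=\eps_{ij}(1+R_{ij})^{1/2}e^{-R_{ij}}.$$
We omit the indices when the pair is clear.

\begin{lemma}\label{l:two}
We have $\int W_i\hQ_i\hQ_j\gtrsim\tau$ and $\int(W_i+\hQ_i^2)(W_j+\hQ_j^2)\lesssim\eps^{3/2}$. Furthermore
\begin{align}
&\|W_iQ_j\|_{4/3}+\|W_jQ_i\|_{4/3}\lesssim w_j^{1/2}\tau,\label{two1}\\
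&\int W_i\hQ_j^2\lesssim\ell\,\tau^2e^{4\gamma R}.\label{two2}
\end{align}
The factor $e^{4\gamma R}$ can be dropped if $\kappa_i\ge(1+2\gamma)\kappa_j$.
\end{lemma}

\begin{proof}
Let $s=|x-x_i|$, $s'=|x-x_j|$ and $\rho=\delta_j+r$. The first bound comes from the region $s\le\delta_i$. The second is the usual interaction estimate for two profiles bounded by $\delta_k^{-2}(1+|x-x_k|/\delta_k)^{-15/4}$.

Where $\delta_j+s'\ge\rho/2$ we have $\hQ_j\lesssim(\tau/\delta_i)e^{\kappa_js}$, and $\|W_ie^{\kappa_is}\|_{4/3}\lesssim\delta_i$. Elsewhere $s\ge\rho/2$ and $W_i\lesssim\delta_i\rho^{-3}e^{-\kappa_js}$, and we use $\|s'^{-2}1_{s'<\rho}\|_{4/3}\lesssim\rho$. This bounds the first term of \eqref{two1}. For the second we exchange the roles of the wells, starting from
$$w_j^{-1/2}Q_i\lesssim\delta_is^{-2}(1+\delta_j/s)^{1/4}(1+\kappa_js)^{1/2}e^{-\kappa_js}.$$
This bound is immediate if $\kappa_i\le\gamma^{-2}\kappa_j$. Otherwise it follows from $(1+\kappa_is)^{1/2}e^{-\kappa_is}\lesssim(\kappa_is)^{-1/4}e^{-\kappa_js}$.

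For \eqref{two2}, let $\kappa'=\kappa_i/(1+2\gamma)$ and $\kappa=\min(\kappa',\kappa_j)$. Then $W_i\lesssim\delta_i^2(\delta_i+s)^{-4}(1+\kappa_is)e^{-2\kappa's}$. Replace the decay rate of $\hQ_j$ by $\kappa$. In the first region use $s'\ge r-s\cos\theta$ and average over the angle $\theta$. The integral is at most a constant times
$$\tau^2e^{2(\kappa_j-\kappa)r}\int_0^\infty\frac{(1+\kappa_is)\,e^{-2(\kappa'-\kappa)s}}{(\delta_i+s)^4(1+\kappa s)^{3/2}}\,s^3\,ds\lesssim\ell\,\tau^2e^{2(\kappa_j-\kappa)r}.$$
In the second region $W_i\lesssim\delta_i^2\rho^{-4}(1+R)e^{-2\kappa s}$, and we integrate around $x_j$ in the same way.
\end{proof}

\subsubsection*{Step 4. Choice of the wells}
By \eqref{bubbles} and Lemma~\ref{l:one} we can write
$$V=\sum_{i=1}^nW_i+E,\qquad\kappa_1\ge\dots\ge\kappa_n,\qquad\|E\|_2\to0,\qquad\eps:=\max_{i<j}\eps_{ij}\to0 .$$
Fix five functions $Z_a\in C_c^\infty$ whose pairing with the tangent space to the bubbles at $U^2$ is nondegenerate. By a degree argument we can adjust the $(\kappa_i,x_i)$ so that $\int E\,Z_a((x-x_i)/\delta_i)\,dx=0$ for all $i$ and $a$. Put
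$$\cW=\Big(\sum_iQ_i^2\Big)^{\frac1{1+\gamma}},\qquad\cD=\int\cW^\gamma E^2,\qquad\cV=\Big\{v\in H^1:\int W_iQ_iv=0\ \ \forall i\Big\},$$
and $\|f\|_*^2=\sup_{v\in\cV}\big(2\ps{f,v}-\ps{v,Hv}\big)$.

\begin{lemma}\label{l:gap}
There is $c>0$ such that $H\ge c(-\Delta)$ on $\cV$, whence $\|f\|_*\lesssim\|f\|_{4/3}$. Moreover
$$2\sum_i\|E\hQ_i\|_*^2\le(1-c)\|E\|_2^2,\qquad2\sum_i\|EQ_i\|_*^2\le(1-c)\cD .$$
\end{lemma}

\begin{proof}
A sequence $v\in\cV$ bounded in $\dot H^1$ has, after rescaling at the $n$ wells, weak limits $v_i\perp U^3$. Along it, $\ps{v,Hv}$ splits into $\sum_i\ps{v_i,(-\Delta-U^2)v_i}$, the Dirichlet energy of the remainder, and $o(1)$. On the sphere $-\Delta-U^2$ is the multiplier $k(k+3)/2$ on harmonics of degree $k$, in $L^2(U^4dx)$. This proves the first claim.

For one bubble the same diagonalization gives $2\|DU\|_*^2\le\|D\|_2^2$. Equality holds only for $k=1$, that is, on the tangent space. By compactness the constant is smaller than one on the orthogonal complement of the $Z_a$.

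Let now $D=\cW^{\gamma/2}E$, normalized in $L^2$. Its rescaled weak limits $D_i$ are orthogonal to the $Z_a$ and satisfy $\sum\|D_i\|_2^2\le1$. Write $EQ_i=D\cdot Q_i\cW^{-\gamma/2}$. The last factor is at most $W_i^{1/2}$ and converges to $U$ in $L^4$ after rescaling. By the splitting above, $\limsup\|EQ_i\|_*^2\le\|D_iU\|_*^2$. The other inequality is obtained in the same way with $D=E$.
\end{proof}

\subsubsection*{Step 5. A priori bounds}
\begin{lemma}\label{l:apriori}
We have $\|E\|_2^2+\eps+|\ps{\hQ_i,H\hQ_j}|\lesssim\gamma M$ and $\nu_j^\gamma/w_j\to1$.
\end{lemma}

\begin{proof}
Define a matrix $A^\sharp$ by $c^TA^\sharp c=\sup_{v\in\cV}-\ps{u,Hu}$, where $u=\sum c_i\hQ_i+v$. It is positive, since $H$ has $n$ negative directions. It differs from $-\ps{\hQ_i,H\hQ_j}$ by the $*$-Gram matrix of the functions $\lambda_i\hQ_i+(V-W_i)\hQ_i$, which is $O(\gamma+\|E\|_2^2+\eps^{3/2})$. By \eqref{norms} and Lemmas~\ref{l:two} and~\ref{l:gap},
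$$2\Tr A^\sharp\le2\sum_i\int EW_i+(1-c)\|E\|_2^2+C(\gamma+\eps^{3/2}).$$
Also $\int V^2\ge n/L_0+2\sum_i\int EW_i+\|E\|_2^2$. Hence $\Tr A^\sharp+\|E\|_2^2\lesssim\fe+\gamma+\eps^{3/2}$.

If $\eps=\eps_{ij}\ge\gamma$, then $R_{ij}\lesssim1$ and $\tau_{ij}\asymp\eps$. In that case $\Tr A^\sharp\ge A^\sharp_{ij}\ge c\eps-C(\gamma+\|E\|_2^2+\eps^{3/2})$. Altogether
\begin{equation}\label{stab}
\Tr A^\sharp+\|E\|_2^2+\eps\lesssim\fe+\gamma\lesssim\gamma\ell .
\end{equation}
If $u\perp W_i\hQ_i$ for all $i<j$, then $|c|\lesssim\delta_j^{-1}\|u\|_2$. So $\nu_j\lesssim\gamma\ell\,\delta_j^{-2}$ by the min-max principle.

It remains to improve the bound on $\fe$, which we do by bounding $J$ from below. Put $d_j=(\ell\delta_j)^{-2}$ and $\ell_j=\log(d_j/\nu_j)\ge\ell-CM$. The function $\phi(s)=\lambda^{-\gamma/2}\min(s,\lambda)^{p/2}$ is $2$-Lipschitz, and $m(\lambda)\le L\lambda^\gamma\|\phi(V)\|_2^2$. We have $\|\phi(W_j)\|_2^2\le\lambda^{-\gamma}w_j/L_1$, and $\|\phi(W_j)\|_2^2\lesssim1/\ell$ if $\lambda\le d_j$. With \eqref{stab} this gives $m(\lambda)\le\sum_{d_k\le\lambda}w_k+C\lambda^\gamma/\ell$. Therefore
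\begin{equation}\label{window}
F(\lambda)-m(\lambda)\ge\sum_{\nu_j\le\lambda<d_j}\nu_j^\gamma-C\lambda^\gamma\sum_{d_k\le\lambda}\min(1,\gamma\ell_k)-\frac{C\lambda^\gamma}\ell .
\end{equation}
Suppose that $\gamma\ell_j\not\to0$ for some $j$, and take such a $j$ with the smallest $\nu_j$. For $\nu_j\le\lambda\le e^{\eta/\gamma}\nu_j$ with $\eta$ small, the second sum in \eqref{window} is $o(1)$. Then $J\gtrsim1$, which is false. So all $\gamma\ell_j\to0$, and this gives $\nu_j^\gamma/w_j\to1$.

Now $F-m\ge\lambda^\gamma/2$ on each interval $[\nu_j,d_j)$, so that $\ell_j\lesssim J/\gamma\lesssim\ell$. Using \eqref{window} once more gives $J\ge\gamma\sum_j\ell_j-C\gamma\ge n\gamma\ell-C\gamma M$. By \eqref{excess}, $\fe\lesssim\gamma M$, and \eqref{stab} concludes the proof.
\end{proof}

\section{Reduction to a pair interaction}

Let $q=p/(p-1)=2-\gamma/(1+\gamma)$ and $\Psi(a,b)=(a+b)^q-a^q-b^q$. The function $\Psi$ is concave in each variable and comparable to $\max(a,b)^{q-1}\min(a,b)$. With the measure $d\omega=\frac{\gamma\sin\pi\gamma}\pi t^{\gamma-1}dt$ on $(0,\infty)$ we have
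$$\lambda^\gamma=\int\log\Big(1+\frac\lambda t\Big)d\omega,\qquad\gamma\lambda^{\gamma-1}=\int\frac{d\omega}{\lambda+t},\qquad\omega([0,\lambda])\asymp\gamma\lambda^\gamma .$$
Put $b_{ij}=\ps{u_i,u_j}$ and $t_{ij}=\int W_ju_iu_j$, so that $t_{ji}-t_{ij}=(\lambda_i-\lambda_j)b_{ij}$. The \emph{attraction} and the \emph{repulsion} of two wells are
\begin{align*}
\cA_{ij}&=L_1(p-1)\int\Psi(Q_i^2,Q_j^2),\\
\Theta_{ij}&=2b_{ij}\int\bigg(\sqrt{\Big(b_{ij}+\frac{t_{ij}}{\lambda_i+t}\Big)\Big(b_{ij}+\frac{t_{ji}}{\lambda_j+t}\Big)}-b_{ij}\bigg)d\omega .
\end{align*}

\begin{proposition}\label{p:red}
There are constants $c,C>0$ such that
$$(L-L_1)\int V^p+c\int|V-\cW|^p\le\sum_{i<j}\cE_{ij},$$
where $\cE_{ij}=(1+C\gamma^2)\cA_{ij}-\Theta_{ij}-c\,w_j\tau_{ij}^2/(\gamma M^2)$.
\end{proposition}

\subsubsection*{Step 1. Overlaps}
Let $B=(\ps{u_i,u_j})=1+b$ and $A=-(\ps{u_i,Hu_j})$. With $\Lambda={\rm diag}(\lambda_i)$ and $f_i=(V-W_i)u_i$ we have $A=\Lambda B+T$, where $T_{ij}=\ps{f_i,u_j}$. By Lemmas~\ref{l:two} and~\ref{l:apriori},
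\begin{equation}\label{sizes}
|A_{ij}|+|T_{ij}|+\lambda_iB_{ij}\lesssim M\sqrt{\lambda_i\lambda_j},\qquad\|f_i\|_{4/3}^2\lesssim M\lambda_i .
\end{equation}
We claim that, for $i<j$,
\begin{equation}\label{overlap}
b_{ij}\lesssim\ell^{-1/3}e^{-R_{ij}/4}.
\end{equation}
If $\lambda_i\ge\ell\lambda_j$ and $R_{ij}\le1$, this follows from \eqref{sizes}. Otherwise $R_{ij}\ge\ell^{-2}$, because $\eps\lesssim\gamma M$. We then use that the mass of $u_k^2$ outside $B_{\rho/\kappa_k}(x_k)$ is $\lesssim\ell^{-1}(1+\log_+(1/\rho))e^{-\rho}$.

\subsubsection*{Step 2. A matrix problem}
Write $u=\sum c_iu_i+v$ with $v\in\cV$. Let $z=B^{-1}(\ps{u_i,v})_i$ and $\alpha=c+z$. Then $\|u\|_2^2\ge\alpha^TB\alpha$, and
$$-\ps{u,Hu}=\alpha^TA\alpha-z^TAz-2c^TTz+2\sum_ic_i\ps{f_i,v}-\ps{v,Hv}.$$
By \eqref{norms}, \eqref{sizes} and Cramer's rule, $\sqrt{\lambda_j}|z_j|\lesssim M^n\ell^{-1/2}\|\nabla v\|_2$. So we may replace $c$ by $\alpha$ and drop $z^TAz$, with an error $o(1)\|\nabla v\|_2^2$. Young's inequality then gives $-\ps{u,Hu}\le\alpha^T(A+\cR)\alpha$, where
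$$\alpha^T\cR\alpha=(1+o(1))\Big\|\sum_i\alpha_if_i\Big\|_*^2+\ell^{-1/2}\sum_{i,j}\alpha_i^2\,\frac{T_{ij}^2}{\lambda_j}.$$
By the min-max principle $A+\cR>0$, and the $\nu_j$ are bounded by the eigenvalues of $B^{-1}(A+\cR)$.

Let $D_t=(\Lambda+t)^{-1/2}$, $X=D_t(A+tB)D_t-B$ and $X'=D_t\cR D_t\ge0$. Both $X$ and $X'$ are $O(M)$. Using $\log(1+x)\le x-cx^2/M$ for $-1<x\le CM$, we find
\begin{align}
\sum_j\nu_j^\gamma-\sum_iw_i&\le\int\log\det\big(1+B^{-1}(X+X')\big)\,d\omega\notag\\
&\le\int\Big(\Tr B^{-1}X+(1+o(1))\Tr X'-\frac{\|X\|_{\rm HS}^2}{M^2}\Big)d\omega.\label{logdet}
\end{align}
In the last line we also used $\|X'\|_{\rm HS}^2\lesssim M\Tr X'$.

\subsubsection*{Step 3. The entries of $X$}
We have $X_{ii}=T_{ii}/(\lambda_i+t)$. For $i<j$ we have
$$X_{ij}=x_{ij}+\frac{\int Eu_iu_j}{\sqrt{(\lambda_i+t)(\lambda_j+t)}},$$
where
$$x_{ij}=\frac{\sum_{k\ne i}\int W_ku_iu_j}{\sqrt{(\lambda_i+t)(\lambda_j+t)}}+b_{ij}\bigg(\sqrt{\frac{\lambda_i+t}{\lambda_j+t}}-1\bigg)\ge0 .$$
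Keeping only $k=j$ gives $2b_{ij}\int x_{ij}\,d\omega\ge\Theta_{ij}$. Put
$$\cG=\int\Big(\sum_iX_{ii}^2+\sum_{i<j}x_{ij}^2\Big)d\omega .$$
The following bounds hold for $i<j$.
\begin{enumerate}
\item[(a)] $w_j\tau_{ij}^2\lesssim\gamma\cG$. Indeed, $x_{ij}\gtrsim t_{ji}/\sqrt{\lambda_i\lambda_j}\gtrsim\tau_{ij}/\gamma$ for $t\le\lambda_j$.
\item[(b)] $\gamma w_ib_{ij}^2\lesssim\cG$ if $\lambda_j\le\lambda_i/2$, since then $x_{ij}\gtrsim b_{ij}$ for $t\le\lambda_i$. In any case $\gamma w_ib_{ij}^2\lesssim(1+R_{ij})^2\cG$. For comparable depths this follows from (a) and $b_{ij}\lesssim(1+R_{ij})\tau_{ij}/\gamma$, which holds because $(g*g)(s)\lesssim(1+s)g(s)$.
\item[(c)] $\gamma w_i(\int Eu_iu_j)^2/(\lambda_i\lambda_j)\lesssim\gamma^{-1}\cD\int W_i\hQ_j^2\lesssim\gamma^{1/2}e^{-R_{ij}}\cD$, by \eqref{two2} and $\eps\lesssim\gamma M$.
\item[(d)] $\int|X_{ij}|\,d\omega\lesssim(\gamma w_i)^{1/2}(\cG+\cD)^{1/2}$, and the same holds for $j=i$. Use (c), the Cauchy--Schwarz inequality on $[0,\lambda_i]$, and the fact that $x_{ij}$ is decreasing with $x_{ij}(t)\lesssim x_{ij}(\lambda_i)\lambda_i/t$ for $t\geq\lambda_i$.
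\end{enumerate}
In particular $\int\|X\|_{\rm HS}^2\,d\omega\ge\cG/2-C\gamma^{1/2}\cD$.

\subsubsection*{Step 4. The linear terms}
Expand $B^{-1}=1-b+b^2B^{-1}$. With $\beta_j=\max_kb_{jk}$, the entries in row $i$ of the last term are $\lesssim\sum_jb_{ij}\beta_j$. We claim that
$$(\gamma w_i)^{1/2}\,b_{ij}\beta_j\lesssim\ell^{-1/3}\cG^{1/2}.$$
If $\lambda_j\le\lambda_i/2$, this follows from (b) and \eqref{overlap}. Otherwise $w_j\gtrsim w_i$ and $b_{ij}\beta_j\le\beta_j^2$, and we apply (b) and \eqref{overlap} to the pair that realizes $\beta_j$.

By (b) and (c), the part of $b_{ij}X_{ij}$ that contains $E$ contributes $O(\gamma^{1/4}(\cG+\cD))$. Using (d) and \eqref{norms} we obtain
$$\int\Tr B^{-1}X\,d\omega\le pL_1\sum_i\int(V-W_i)Q_i^2-\sum_{i<j}\Theta_{ij}+C\ell^{-1/3}(\cG+\cD).$$

Next, $\int\Tr X'\,d\omega=\sum_i\gamma\lambda_i^{\gamma-1}\cR_{ii}$. By \eqref{two1} and (a), $\|W_kQ_i\|_{4/3}^2\lesssim\gamma\cG$ for $k\ne i$. This bound, (c) and the definition of $\cG$ give $\gamma w_iT_{ij}^2/(\lambda_i\lambda_j)\lesssim\cG+\cD$ for all $i,j$. Hence, by Lemma~\ref{l:gap} and with a smaller $c$,
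$$\int\Tr X'\,d\omega\le(1-c)L_1\cD+C\ell^{-1/2}\cG .$$
Since $\ell^{-1/3}\ll M^{-2}$, inequality \eqref{logdet} becomes
\begin{equation}\label{almost}
\sum_j\nu_j^\gamma\le\sum_iw_i+pL_1\sum_i\int(V-W_i)Q_i^2-\sum_{i<j}\Theta_{ij}+(1-c)L_1\cD-\frac{c\,\cG}{M^2}.
\end{equation}

\subsubsection*{Step 5. Conclusion}
Since $w_i=L_1\int W_iQ_i^2$, we have the identity
\begin{multline}\label{young}
\sum_iw_i+pL_1\sum_i\int(V-W_i)Q_i^2-L_1\int V^p\\
=L_1(p-1)\int\Big(\big(\sum_iQ_i^2\big)^q-\sum_iQ_i^{2q}\Big)-L_1\mathcal B,
\end{multline}
where $\mathcal B=\int\big(V^p-pV\cW^{p-1}+(p-1)\cW^p\big)$. By the separate concavity of $\Psi$, the first term on the right is at most $\sum_{i<j}\cA_{ij}$.

As $p\ge2$, $\mathcal B$ bounds both $\int|V-\cW|^p$ and $\int\cW^\gamma(V-\cW)^2$. At a point where $W_i$ is the largest well,
$$0\le\sum_kW_k-\cW\lesssim\gamma\sum_{k\ne i}W_k\Big(1+\log\frac{W_i}{W_k}\Big).$$
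Therefore $\int\cW^\gamma(\sum_kW_k-\cW)^2\lesssim\gamma^2\sum\cA_{ij}$, and $\cD\le(1+\eta)\mathcal B+C_\eta\gamma^2\sum\cA_{ij}$ for every $\eta>0$. Inserting this in \eqref{almost}, and using (a) and $\sum_j\nu_j^\gamma=L\int V^p$, proves Proposition~\ref{p:red}.\qed

\section{The pair interaction}

\begin{proposition}[Sticky wells]\label{p:pair}
There are $\beta=e^{-(2+o(1))R_\gamma}$ and $R_*=(1+o(1))R_\gamma$ with the following properties. Consider a sequence of pairs of wells along which $\cE_{ij}/(\beta w_j)$ has a limit $\sigma\in[-\infty,\infty]$.
\begin{enumerate}
\item[(i)] We have $\sigma\le1$. If $\sigma>0$, then $\kappa_i/\kappa_j=1+o(\gamma)$ and $R_{ij}/R_\gamma\to1$.
\item[(ii)] If $\kappa_i/\kappa_j=1+o(\gamma)$ and $\limsup R_{ij}/R_\gamma<1$, then $\sigma=-\infty$.
\item[(iii)] Two wells of depth one at distance $R_*$ satisfy $\cA-\Theta=(1+o(1))\beta$ and $\Theta\asymp\beta/\gamma$.
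\end{enumerate}
\end{proposition}

\subsubsection*{Step 1. The easy ranges}
We have $\cA_{ij}\lesssim\int W_iQ_j^2$. Suppose that $\kappa_i\ge(1+2\gamma)\kappa_j$ or $R_{ij}\le\ell/(8\gamma)$. Then \eqref{two2} gives $\cA_{ij}\lesssim\ell\gamma^{-1/2}w_j\tau^2$, and hence $\cE_{ij}\le-cw_j\tau^2/(\gamma M^2)$. If instead $R_{ij}\ge3\ell/\gamma$, then \eqref{two2} gives $\cE_{ij}\lesssim w_je^{-(6-o(1))\ell/\gamma}$. Both bounds imply (i) and (ii) in their ranges.

By scaling it remains to consider depths $\kappa_{1,2}=1\pm\vartheta$ with $0\le\vartheta\le\gamma$, at a distance $R\in[\ell/(8\gamma),4\ell/\gamma]$. Here $1/R=o(\gamma)$. We put
$$\zeta=\vartheta R\lesssim\ell,\qquad\phi=\frac{\sinh2\zeta}{2\zeta}.$$

\subsubsection*{Step 2. The repulsion}
We have $Q_k=(-\Delta+\lambda_k)^{-1}(W_kQ_k)$. The product of the two resolvents has for kernel the average of $K_0(\sqrt\lambda s)/(8\pi^2)$ over $\lambda\in[\lambda_2,\lambda_1]$. By Lemma~\ref{l:one}, up to factors $1+O(\vartheta+1/R)$,
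\begin{gather*}
\ps{Q_1,Q_2}=c\,a^2R^{-1/2}e^{-R}\,\frac{\sinh\zeta}\zeta,\\
\int W_2Q_1Q_2=a^2g(R)e^{-\zeta},\qquad\int W_1Q_1Q_2=a^2g(R)e^{\zeta},
\end{gather*}
with a universal constant $c$. In particular $t_{21}/b_{12}=O(\vartheta+1/R)$. Expanding the square root in the definition of $\Theta$ gives
\begin{align}
\Theta&=\gamma b_{12}(t_{12}+t_{21})\big(1+O(\vartheta+1/R)\big)\notag\\
&=\Theta_0(R)\,\phi\,\Big(1+O\Big(\frac{1+\zeta}R\Big)\Big),\label{Theta}
\end{align}
where $\Theta_0(R)=C_\gamma R^{-2}e^{-2R}$ and $C_\gamma\asymp\delta^4/\gamma$.

\subsubsection*{Step 3. The attraction at equal depths}
Let $\cA_0(R)$ be the attraction for $\vartheta=0$, and let $\mathbb P$ be the probability measure proportional to its integrand. Let $r_1,r_2$ be the distances to the two centers, $s=\min(r_1,r_2)$ and $z=r_1+r_2-R$. In these bipolar coordinates, Lemma~\ref{l:one} shows that $\Psi\,dx$ is comparable to
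\begin{equation}\label{density}
\delta^4R^{-3}e^{-2R}\,\frac{s(1+s)}{(\delta+s)^4}\,e^{2\gamma s}\sqrt{z(2s-z)}\;e^{-2z}\,ds\,dz,\qquad0\le z\le2s\le R+z .
\end{equation}
This holds for $z\le R$, and the remaining region is exponentially smaller. Hence
\begin{gather*}
\cA_0(R)\asymp\delta^4R^{-3}e^{-2R}\big(\ell+\gamma^{-1}R^{-3/2}e^{\gamma R}\big),\\
h(R):=\frac{\cA_0(R)}{\Theta_0(R)}\asymp\frac{\gamma\ell}R+\frac{e^{\gamma R}}{R^{5/2}} .
\end{gather*}

On the interval $\mathcal I=[0.9R_\gamma,1.1R_\gamma]$, the density \eqref{density} gives
$$\mathbb E\,\frac{1+z}s=o(\gamma),\qquad\mathbb P\big(|r_1-r_2|>\eta R\big)\lesssim\gamma^{\eta}\quad\text{for }0<\eta<1 .$$
When the centers move apart symmetrically, $\partial_R\log Q_k^2=-1+O((1+z)/s)$ for both wells. As $\Psi$ is homogeneous of degree $q$, we get $\partial_R\log\cA_0=-q+o(\gamma)$. Thus
\begin{equation}\label{slope}
\partial_R\log h=\gamma(1+o(1))\quad\text{on }\mathcal I .
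\end{equation}
So $h=1$ at a unique $R_1\in\mathcal I$, and $R_1/R_\gamma\to1$. We set
$$\beta=\frac\gamma{2e}\,\Theta_0(R_1),\qquad R_*=R_1+\frac12 .$$
For $|x|\le\ell^2$ we have
\begin{equation}\label{peak}
\Theta_0(R_1+x)\big(h(R_1+x)-1\big)=(1+o(1))\,\beta\cdot2x\,e^{1-2x},
\end{equation}
and $2xe^{1-2x}$ attains its maximum $1$ at $x=1/2$. This proves (iii).

\subsubsection*{Step 4. Unequal depths}
By Lemma~\ref{l:one}, turning on $\vartheta$ multiplies $Q_1^2$ by $e^{-2\vartheta r_1+O(\vartheta)}$ and $Q_2^2$ by $e^{2\vartheta r_2+O(\vartheta)}$. The logarithmic derivatives of $\Psi$ lie in $[q-1,1]$ and add up to $q$. Using the symmetry of $\mathbb P$ we find
$$\cA\le\cA_0(R)\,(1+C\gamma\zeta)\;\mathbb E\Big[\cosh\big(2\vartheta(r_1-r_2)\big)\,e^{\gamma\vartheta z}\Big].$$
Now $\cosh(2\eta\zeta)-1\le3\eta^2(\phi-1)$ and $\cosh2\zeta-1\lesssim\ell(\phi-1)$. Hence $\cA\lesssim\ell\phi\,\cA_0$ in all cases. On $\mathcal I$, splitting the expectation at $|r_1-r_2|=\eta R$ gives
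$$\cA\le\cA_0\big(1+o(\gamma)+o(1)(\phi-1)\big).$$

For $R\le0.9R_\gamma$ we have $h\lesssim\gamma^{1/5}$, so $\cE\le-\Theta/2$ and $\sigma=-\infty$. For $R\ge R_1+\ell^2$ we have $\cA=o(\beta)$, so $\sigma\le0$. In between, $h\le1+o(1)$ and \eqref{Theta} gives
$$\cE\le\Theta_0(R)\Big(h(R)-1+o(\gamma)-\frac{\phi-1}2\Big).$$
By \eqref{slope} and \eqref{peak}, $\sigma\le1$, and $\sigma=-\infty$ if $R-R_1\to-\infty$. Finally, $\sigma>0$ forces $R-R_1=O(1)$ and $\zeta\to0$, hence $\vartheta=o(\gamma)$. This proves (i) and (ii).\qed

\section{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:D4}}

\subsubsection*{Step 1. Lower bound}
Let $Y$ be a packing with $m\le N$ points and $k$ contacts. Place wells of depth one at the points $R_*y_i$ and take $V=\cW$. On the span of the $u_i$ we have $A=B+T$. Here $b_{ij}$ and $T_{ij}$ are at most $e^{-(1-o(1))R_*}$, and $T_{ii}\le e^{-(2-o(1))R_*}$.

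Since $W_i\le\cW\le\sum_jW_j$, we also have $0\le T_{ij}\le t_{ij}+e^{-(2-o(1))R_*}$ for $i\ne j$. By the min-max principle,
$$\sum_{j\le m}\nu_j(\cW)^\gamma\ge\Tr(1+B^{-1}T)^\gamma\ge m+\gamma\sum_iT_{ii}-\gamma\sum_{i<j}\big(2b_{ij}t_{ij}+Ct_{ij}^2\big)-o(\beta).$$
For a contact, the last summand times $\gamma$ is $\Theta(1+O(1/R_*))=\Theta+o(\beta)$, by \eqref{Theta} and (iii). For the other pairs it is $o(\beta)$.

We now use \eqref{young}, with $\mathcal B=0$. Its integrand is at least $\Psi(Q_i^2,Q_j^2)$ wherever $i$ and $j$ are the two nearest wells. For a contact this includes the set where $s\ge R_*/20$ and $z\le\sqrt{R_*}$. Indeed, a point at distance $u\le1/2$ from an end of a contact segment is at distance at least $\sqrt{1-u+u^2}>1-u$ from every other point of $Y$. By \eqref{density}, the complement of that set has $\mathbb P$-measure $o(\gamma)$. Therefore
$$\sum_{j\le m}\nu_j(\cW)^\gamma-L_1\int\cW^p\ge k\beta-o(\beta).$$
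As $L_1\int\cW^p\to m$, we conclude that
\begin{equation}\label{lower}
L/L_1-1\ge\beta\big(z_N/2-o(1)\big).
\end{equation}

\subsubsection*{Step 2. Upper bound and shape}
Let $V$ be an optimizer. Join two of its wells by a \emph{bond} if their limit $\sigma$ in Proposition~\ref{p:pair} is positive. In a connected component $\mathcal C$ of this graph all depths agree up to a factor $1+o(\gamma)$. We call $w_{\mathcal C}$ their common weight $w_i$, defined up to a factor $1+o(1)$. The relative positions of the centers, measured in units of $R_\gamma/\kappa_i$, converge, and the bonds get length one.

If the limit is a packing $Y_{\mathcal C}$, put $z_{\mathcal C}=z(Y_{\mathcal C})\le z_N$. By (i), the pairs in $\mathcal C$ then contribute at most $\beta w_{\mathcal C}(\#\mathcal C\,z_{\mathcal C}/2+o(1))$. If the limit is not a packing, their total is negative by (i) and (ii), and we put $z_{\mathcal C}=0$. Pairs from different components contribute at most $o(\beta w_1)$.

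By Lemma~\ref{l:apriori}, $L_1\int V^p=(1+o(1))\sum_iw_i$. Proposition~\ref{p:red} thus yields
$$\Big(\frac L{L_1}-1\Big)\sum_{\mathcal C}\#\mathcal C\,w_{\mathcal C}+c\int|V-\cW|^p\le\frac\beta2\sum_{\mathcal C}\#\mathcal C\,w_{\mathcal C}\big(z_{\mathcal C}+o(1)\big).$$
Comparing with \eqref{lower} gives $L/L_1-1=\beta(z_N/2+o(1))$. Since $z_2=1$ and $L_1\to L_0$, this proves \eqref{main}.

It also shows that $z_{\mathcal C}=z_N$ for every component with $w_{\mathcal C}/w_1\not\to0$. There is only one such component. Otherwise we could slide two of the packings until they touch, and obtain one with at most $N$ points and $z>z_N$.

Rescale so that a well of this component has depth one. The other components tend to zero in $L^p$, and so do $V-\cW$ and $\cW-\sum_iW_i$. This is \eqref{shape}, and Theorem~\ref{t:main} is proved.\qed

\subsubsection*{Step 3. The lattice}
We use two facts about $\R^4$. At most $24$ unit vectors can have mutual angles $\ge\pi/3$ \cite{Mu}. Any $24$ such vectors form an isometric copy of the root system of $D_4$ \cite{LLM}.

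The first fact gives $z_N\le24$, and large pieces of $D_4$ give $z_N\to24$. Hence the proportion of points of $Y_N$ with fewer than $24$ contacts tends to zero. For fixed $k$, the same is true of the points within $k$ contacts of such a point.

Let $y$ and $y'=y+\alpha$ be in contact, both with $24$ contacts, and let $\Sigma,\Sigma'$ be their root systems. The vector $\alpha$ and the eight roots $\alpha'\in\Sigma$ at angle $\pi/3$ from it generate the lattice $\mathbb Z\Sigma$. The vectors $-\alpha$ and $\alpha'-\alpha$ play the same role in $\Sigma'$. So $\mathbb Z\Sigma=\mathbb Z\Sigma'$.

By induction, for all but a vanishing proportion of the points $y$, the packing contains every point of $y+\mathbb Z\Sigma$ within $k$ steps of $y$. The covering radius of $D_4$ is $1/\sqrt2<1$. For $k$ large there is therefore no room for another point in $B_\rho(y)$. This proves Corollary~\ref{c:D4}.\qed

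\end{document}
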